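\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Nonlinear Anderson localized states in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct spatially localized, time quasi-periodic solutions, with any number of frequencies, to the cubic Schr\"odinger equation on the real line with a white noise potential, for almost every realization. This carries the KAM theory of nonlinear random Schr\"odinger equations from the lattice to the continuum, where the spectrum is dense and unbounded and the localization length diverges with the energy.
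\end{abstract}

\maketitle

\section{Introduction and the main theorem}

We consider the nonlinear random Schr\"odinger equation on the line:
\begin{equation}\label{nls}
i\partial_tu=Hu+\delta|u|^2u,\qquad H=-\partial_x^2+B'(x),\quad x\in\R,
\end{equation}
where $B$ is a two-sided Brownian motion. The domain $\mathcal D(H)$ consists of the $\psi\in L^2$ such that $\psi$ and $\psi'-B\psi$ are locally absolutely continuous and $H\psi=-(\psi'-B\psi)'-B\psi'\in L^2$.

We use the following facts from Dumaz and Labb\'e \cite{DL}. Almost surely $H$ is self-adjoint, is in the limit point case at $\pm\infty$, and has pure point spectrum equal to $\R$. The Lyapunov exponent is
\begin{equation}\label{lyap}
\gamma(E)=\frac{\int_0^\infty v^{1/2}e^{-2Ev-v^3/6}\,dv}{2\int_0^\infty v^{-1/2}e^{-2Ev-v^3/6}\,dv}.
\end{equation}
So $\gamma(E)\ge c/(1+|E|)$ on $\R$, and $\gamma(E)\sim1/(8E)$ as $E\to+\infty$.

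Let $\{\phi_j\}$ be a real orthonormal eigenbasis, with eigenvalues $\mu_j$. We call $\phi_{\alpha_1},\dots,\phi_{\alpha_b}$ a \emph{separated family} if there are disjoint bounded intervals $I_k$ with $\int_{I_k}\phi_{\alpha_k}^2>1-\frac1{8b}$, and if the matrix
\[
\mathcal A_{kk}=\int\phi_{\alpha_k}^4,\qquad \mathcal A_{kl}=2\int\phi_{\alpha_k}^2\phi_{\alpha_l}^2\quad(k\ne l)
\]
is invertible.

\begin{theorem}\label{main}
For each $b\ge1$ there is $c>0$ such that the following holds almost surely. For every separated family $\phi_{\alpha_1},\dots,\phi_{\alpha_b}$ there is $\delta_0>0$ such that, for $0<\delta\le\delta_0$, there is a set $A_\delta\subset[1,2]^b$ of measure at least $1-\delta^c$ with this property. For $a\in A_\delta$ the frequencies
\begin{equation}\label{freq}
\omega_k=\mu_{\alpha_k}+\delta\sum_{l=1}^b\mathcal A_{kl}a_l^2,\qquad k=1,\dots,b,
\end{equation}
are rationally independent, and \eqref{nls} has a solution $u\in C(\R;\mathcal D(H))\cap C^1(\R;L^2)$ of the form
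\[
u(t,x)=\sum_{n\in\Z^b}\hat u(n,x)e^{-in\cdot\omega t}=\sum_{k=1}^ba_ke^{-i\omega_kt}\phi_{\alpha_k}(x)+O(\delta^{1/3}),
\]
where the error is uniform in $(t,x)$ and
\[
|\hat u(n,x)|\le C\exp\big(-|n|^{1/10}-|x|^{1/500}\big).
\]
Moreover, there are separated families with $\mu_{\alpha_1},\dots,\mu_{\alpha_b}$ in any prescribed nonempty open intervals.
\end{theorem}

\begin{remark}
The proof applies equally to the focusing sign. By scaling, $B'$ may be replaced by $sB'$ for any $s\neq0$, so the disorder is arbitrary. The decay exponents are not optimized. We do not address the stability of the solutions.
\end{remark}

\subsection{About Theorem \ref{main}}
The search for localized invariant tori in nonlinear disordered systems goes back to Fr\"ohlich, Spencer and Wayne \cite{FSW}; see \cite{B2,FKS} for surveys. On the lattice, Albanese and Fr\"ohlich \cite{AF} found standing waves, and Bourgain and Wang \cite{BW} found quasi-periodic solutions at large disorder. Liu and Wang \cite{LW} then reached arbitrary disorder on $\Z$. Quasi-periodic lattice potentials are treated in \cite{SW}.

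In the continuum, KAM theory has relied on discrete spectrum, coming from a compact domain \cite{CW,B1,BB} or a confining potential \cite{GT}. The closest results are those of Dong, Jian and Yuan \cite{DJY1,DJY2}, who construct KAM tori for almost every white noise potential on a \emph{bounded interval}. On the whole line the Cauchy problem for \eqref{nls} is studied in \cite{MZ}. To our knowledge, no localized solution with two or more frequencies was known for a nonlinear Schr\"odinger equation on $\R$ with a stationary random potential.

The obstacle is at high energy. On the lattice the spectrum is bounded. On an interval the gaps near $E$ grow like $\sqrt E$. On the line, eigenfunctions near $E$ have length of order $E$, so about $\sqrt E$ of them per unit of energy overlap a given wave packet. The relevant gaps therefore \emph{shrink}, and the high harmonics of $u$ meet a spectrum that looks more and more continuous. Coupling to continuous spectrum is known to destroy localized oscillations \cite{SoW}. Theorem \ref{main} shows that for \eqref{nls} they survive.

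\subsection{Ideas of the proof}
The key idea is that of Liu and Wang \cite{LW}. One fixes a good potential, works in its eigenbasis, and takes the amplitudes as the only parameters. These move $\omega$ by only $O(\delta)$, which is compensated by a probabilistic clustering property of the harmonics of the eigenvalues. The Newton scheme is that of Craig, Wayne and Bourgain \cite{CW,B1}. The combination of Cartan's estimate with a sublinear count of bad sites is from \cite{BGS}.

\subsection{The good potentials}
The main new ingredient is a second clustering property, at high energies (Lemma \ref{high}). It concerns the resolvent restricted to the region occupied by the packet, and not the eigenvalues. This restricted resolvent is small unless two phases match. The noise makes the phases at different energies nearly independent, so few harmonics in a box can be resonant at once, \emph{whatever} the Diophantine frequency.

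\subsection{Small and large scale analysis}
Up to scales $\delta^{-c}$ we use the clustering of \cite{LW}. At larger scales we count resonances in two ways. At low energy there are few of them, and a Diophantine condition suffices. At high energy the linearized operator is monotone in the spectral parameter. Its resonances are then Lipschitz in $\omega$ and can be separated by eigenvalue variation, a device used in \cite{BB}. No semi-algebraic geometry is needed.

\subsection{Organization of the paper}
Sects.~2 and 3 construct the good potentials. Sect.~4 proves a large deviation theorem. Sects.~5 and 6 solve \eqref{nls}. Two standard lemmas are proved in the appendices.

We write $\la x\ra=1+|x|$, and $|n|$ for the sup norm. Throughout,
\[
\kappa=\tfrac1{10},\qquad\sigma=\tfrac1{100},\qquad\nu=\tfrac1{500},\qquad\rho(x)=e^{-|x|^\nu}.
\]
A constant $C$ in a power such as $L^C$ depends only on $b$. In almost sure statements, other constants and the meaning of ``large'' and ``small'' may depend on the realization and on the separated family.

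\section{The white noise operator in finite volumes}

Let $\Delta_m=[m,m+1]$, $\xi_m=B(m+1)-B(m)$ and $\beta_m=\sup_{\Delta_m}|B-B(m)|$. For solutions of $H\psi=z\psi$, let $M_z(x,y)$ be the matrix of determinant one taking $(\psi,\psi')(y)$ to $(\psi,\psi')(x)$. For $Y\in\mathbb N$, let $H_Y$ be the Dirichlet restriction of $H$ to $[-Y,Y]$.

\begin{lemma}\label{local}
With norms in $L^2(\Delta_m)$ and $x,y\in\Delta_m$,
\begin{align}
|\psi(x)|+|\psi'(x)|&\le C(1+\beta_m)^2(\|\psi\|+\|H\psi\|),\label{ell}\\
\Big|\int_{\Delta_m}|\psi|^2dB\Big|&\le\tfrac12\|\psi'\|^2+C(1+\beta_m)^2\|\psi\|^2,\label{form}\\
\|M_z(x,y)\|&\le C\la z\ra\exp(C\beta_m+C|\operatorname{Im}\sqrt z|).\label{tm}
\end{align}
\end{lemma}

See Appendix \ref{appA}. Applying \eqref{ell} to linear combinations of normalized eigenfunctions $\phi_\lambda$ of $H$ or $H_Y$ gives
\begin{equation}\label{count}
\sum_{|\lambda|\le X}\phi_\lambda(x)^2\le C(1+\beta_m)^4X^2,\qquad x\in\Delta_m,\ X\ge1.
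\end{equation}
Let $\mathcal B_Y$ be the event that $\beta_m\le(\log Y)^{2/3}$ for $|m|\le Y$. Almost surely it holds for all large $Y$. On $\mathcal B_Y$, for $Y$ large, $H_Y\ge-C(\log Y)^{4/3}$ and $H_Y$ has at most $Y^4$ eigenvalues below $2Y$. Also, at eigenvalues below $Y$, the matrices in \eqref{tm} are bounded by $Y^2$.

\subsection{Spacing of the eigenvalues}
Let $\{f_p\}_{p\ge0}$ be the cosine basis of $L^2(\Delta_m)$ and put $\mathfrak m_m(\psi)=\sum_p\la p\ra^{-2}|\la f_p,\psi\ra|^2$. By Cauchy--Schwarz and \eqref{ell}, an eigenfunction with eigenvalue $\lambda$ satisfies
\begin{equation}\label{mlow}
\mathfrak m_m(\phi_\lambda)\ge c(1+\beta_m)^{-4}\la\lambda\ra^{-2}\|\phi_\lambda\|^2_{L^2(\Delta_m)}.
\end{equation}
We recall spectral averaging \cite[Sect.~4]{CH}. If $H^\circ$ is self-adjoint, $P$ is an orthogonal projection and $f\in\operatorname{Ran}P$, then for Borel sets $S$,
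\[
\int e^{-t^2/2}\la f,1_S(H^\circ+tP)f\ra\,dt\le C|S|\,\|f\|^2.
\]
The noise $B'-\xi_m1_{\Delta_m}$ is independent of $\xi_m$. So if a random function $F(E)\ge0$ depends only on that noise, then for both $H$ and $H_Y$,
\begin{equation}\label{avg}
\E\sum_\lambda\mathfrak m_m(\phi_\lambda)F(\lambda)\le C\int\E F(E)\,dE.
\end{equation}

The next lemma replaces the Minami estimate \cite{Mi}. Its proof follows Klopp's inverse tunneling idea \cite{K}.

\begin{lemma}\label{minami}
There is $\tau_0$ such that almost surely, for large $Y$, the eigenvalues of $H_Y$ in $[-Y,Y]$ are at least $Y^{-\tau_0}$ apart.
\end{lemma}

\begin{proof}
Suppose that $\mathcal B_Y$ holds and that $\phi,\tilde\phi$ are orthonormal eigenfunctions with eigenvalues in $[-Y,Y]$ and $|\lambda-\tilde\lambda|\le\eta$. Choose $m$ with $\|\phi\|^2_{L^2(\Delta_m)}\ge1/(2Y)$. The Cauchy data of $\phi$ at $m$ have norm at least $Y^{-C}$, and those of $\tilde\phi$ at most $Y^C$. Their Wronskian is $(\lambda-\tilde\lambda)\int_{-Y}^m\phi\tilde\phi$, of size at most $\eta$. Hence for some real $s$, the data of $\psi=\tilde\phi-s\phi$ at $m$ are $O(Y^C\eta)$. By Duhamel's formula, $\|\psi\|_{L^2(\Delta_m)}\le Y^C\eta$.

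We also have $\|\psi\|\ge1$ and $\|(H_Y-\lambda)\psi\|\le\eta$. So $\lambda$ is within $Y^C\eta$ of one of the lowest $Y^4$ eigenvalues of $H_Y-\xi_m1_{\Delta_m}$. This confines $\lambda$ to a set of measure $Y^C\eta$ that does not depend on $\xi_m$. Since $\mathfrak m_m(\phi)\ge Y^{-C}$, \eqref{avg} summed over $m$ bounds the probability by $Y^C\eta$. Take $\eta=Y^{-\tau_0}$ and use Borel--Cantelli.
\end{proof}

\subsection{Estimates on the harmonics}
As in \cite{LW}, we vary the potential where one of the eigenfunctions lives.

\begin{lemma}\label{harm}
There is $\tau_1=\tau_1(b)$ with the following property. Fix disjoint bounded intervals $I_1,\dots,I_b$. Almost surely, for large $Y$, let $\lambda_1,\dots,\lambda_b,\lambda,\tilde\lambda\in[-Y,Y]$ be eigenvalues of $H_Y$, with $\int_{I_k}\phi_{\lambda_k}^2\ge1-\frac1{4b}$ for all $k$. Then for $0<|n|\le Y$ each of the following has modulus at least $Y^{-\tau_1}$:
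\begin{enumerate}
\item $\sum n_k\lambda_k$;
\item $\sum n_k\lambda_k+\lambda-\tilde\lambda$, if $|n|\ge2$;
\item $\sum n_k\lambda_k-\lambda$, if $\sum n_k=1$ and some $n_k<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$ and the positions of the eigenvalues in increasing order. On $\mathcal B_Y$ the positions are at most $Y^4$, so there are $Y^C$ choices. Let $f$ be the combination in question. In cases (1) and (2) choose $k$ with $|n_k|=|n|$. In case (3) let $n_k$ be the most negative entry.

Let $\xi$ be the mean of the noise over $I_k$, and condition on $B'-\xi1_{I_k}$. The eigenvalues are simple and analytic in $\xi$, and the derivative of each is the mass of its eigenfunction in $I_k$. Where the concentration hypothesis holds, $|\sum_ln_l\lambda_l'|\ge\frac34|n|$ in cases (1) and (2). In case (3) the positive entries of $n$ sum to at most $b|n_k|$, so $f'\le-(\frac34-\frac1{4b})|n_k|$. In all cases $|f'|\ge\frac12$ there.

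The sum of the lowest $p$ eigenvalues is concave in $\xi$, with derivative in $[0,p]$. So the derivative of the $p$-th eigenvalue has total variation at most $2p$, and $f'$ has total variation at most $Y^C$. Cut $\R$ into $Y^C$ intervals on which $f'$ oscillates by at most $\frac14$. In each of them, $\{|f|\le\eta,\ |f'|\ge\frac12\}$ has measure at most $8\eta$. Since $\xi$ has a bounded density, Borel--Cantelli concludes.
\end{proof}

\section{The white noise operator on the line}

\subsection{Localization, uniformly in the energy}

\begin{lemma}\label{fixedE}
There is $C$ such that, with $\ell(E)=C\la E\ra^8$, for all $E\in\R$, $n\ge1$ and unit vectors $v\in\R^2$,
\[
\Pp\big(|M_E(n,0)v|\le e^{n/\ell(E)}\big)\le Ce^{-n/\ell(E)}.
\]
\end{lemma}

\begin{proof}
Write $M_n=M_E(n,0)$. We first show that for real unit vectors $v,v'$,
\begin{equation}\label{logb}
\E\log|\la v',M_1v\ra|\ge-C\la E\ra.
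\end{equation}
Let $M^\circ_z$ be the transfer matrix across $\Delta_0$ for the bridge $B(x)-\xi_0x$, and let $\beta^\circ$ be the supremum of the modulus of this bridge. Put $f(z)=\la v',M_z^\circ v\ra$, so that $\la v',M_1v\ra=f(E-\xi_0)$. The function $f$ is entire, and $\log|f(z)|\le C(\la z\ra^{1/2}+\beta^\circ)$. The solution $\psi$ at $z=E+i$ with data $v$ satisfies
\[
\int_0^1|\psi|^2=|\operatorname{Im}\bar\psi(1)\psi'(1)|\le|f(E+i)|\,|M^\circ_{E+i}v|.
\]
By \eqref{ell} and \eqref{tm}, $\log|f(E+i)|\ge-C(\la E\ra+\beta^\circ)$. Poisson's inequality in the upper half plane now gives $\int\log^-|f(E+t)|(1+t^2)^{-1}dt\le C(\la E\ra+\beta^\circ)$, and \eqref{logb} follows.

Take for $v'$ the most expanded direction of $M_E(n+1,1)$, which is independent of $M_1$. Subadditivity gives $\E\log\|M_n\|\ge n\gamma(E)$. Hence $\E\log|M_{n+1}v|\ge n\gamma(E)-C\la E\ra$. By \eqref{lyap}, the increment $Z$ of $\log|M_nv|$ over a block of length $n_0=\lceil C\la E\ra^2\rceil$ has conditional mean at least $1$. By \eqref{tm}, it satisfies $\E e^{c|Z|/\la E\ra^3}\le2$ conditionally on the past. So for $s=c\la E\ra^{-6}$, with $c$ small, the conditional mean of $e^{-sZ}$ is at most $e^{-s/2}$. Therefore $\E|M_nv|^{-s}\le Ce^{-sn/(2n_0)}$. Markov's inequality gives the claim with $\ell\ge4n_0/s$.
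\end{proof}

Let the \emph{localization center} $x_j$ be an integer $m$ maximizing $\|\phi_j\|_{L^2(\Delta_m)}$, and put $h_j=2+|x_j|+|\mu_j|$. The next lemma is a form of semi-uniform localization \cite{DJLS} with explicit dependence on the energy. The proof uses averaging in the manner of \cite{KS}.

\begin{lemma}\label{sule}
Almost surely there is $C_B$ such that for all $j$,
\[
|\phi_j(x)|+|\phi_j'(x)|\le e^{-|x-x_j|^{1/2}}\quad\text{if }\ |x-x_j|\ge C_B\big(\la\mu_j\ra^{20}+|x_j|^{1/2}\big).
\]
\end{lemma}

\begin{proof}
For $n\ge m+2$, let $\mathcal E_{m,n}(E)$ be the event that $H\psi=E\psi$ has a real solution, square integrable at $+\infty$, whose Cauchy data $y$ satisfy
\[
|y(n)|>e^{-(n-m-1)/\ell(E)}|y(m+1)|.
\]
Such a solution is unique up to a factor. Its existence and its direction at $n$ depend only on the noise in $[n,\infty)$. Lemma \ref{fixedE}, applied from $n$ back to $m+1$, gives $\Pp(\mathcal E_{m,n}(E))\le Ce^{-|n-m|/\ell(E)}$. Define the events for $n\le m-1$ symmetrically. None of them involves the noise in $\Delta_m$.

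Apply \eqref{avg} to $F_m(E)=\la E\ra^{-10}\sum_ne^{|n-m|/(2\ell(E))}1_{\mathcal E_{m,n}(E)}$, and sum over $m$ with weight $\la m\ra^{-2}$. Almost surely $\mathfrak m_m(\phi_j)F_m(\mu_j)\le C\la m\ra^2$ for all $m$ and $j$.

Now take $m=x_j$. If $\mathcal E_{m,n}(\mu_j)$ fails, we bound $\phi_j$ on $\Delta_n$ by \eqref{ell} and \eqref{tm}. If it holds, we use $\|\phi_j\|_{L^2(\Delta_n)}\le\|\phi_j\|_{L^2(\Delta_m)}$, \eqref{mlow} and \eqref{ell}. Either way, on $\Delta_n$,
\[
|\phi_j|+|\phi_j'|\le C(\la m\ra\la n\ra)^C\exp\Big(C\la\mu_j\ra^{1/2}-\frac{|n-m|}{4\ell(\mu_j)}\Big).
\]
In the stated range $\ell(\mu_j)\le C|n-m|^{2/5}$, and the lemma follows.
\end{proof}

\subsection{Clustering at high energies}
Given $\tau'$, call $\omega\in\R^b$ \emph{$L$-Diophantine} if $|\omega|\le L$ and $|n\cdot\omega|\ge L^{-\tau'}$ for $0<|n|\le2L$. Put
\[
g_L(E)=\rho\,(H-E-i\eta)^{-1}\rho,\qquad\eta=e^{-L^{2\sigma}}.
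\]

\begin{lemma}\label{high}
There is $A=A(b,\tau')$ such that almost surely, for all large integers $L$:
\begin{enumerate}
\item for $L^A\le E\le e^{L^\sigma}$, $g_L(E)$ is the sum of an operator of rank at most $2$ and an operator of norm at most $1$;
\item for $L^A\le\theta\le e^{L^\sigma}$ and every $L$-Diophantine $\omega$,
\[
\#\{|n|\le L:\ \|g_L(\theta+n\cdot\omega)\|>1\}\le L^{3\sigma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|g_L'\|\le\eta^{-2}$, it suffices to treat $(\theta,\omega)$ in a net of mesh $\eta^3$, with the thresholds $1$ and $L^{-\tau'}$ halved. The net has at most $\exp(CL^{2\sigma})$ points. Fix one, and put
\[
k=\sqrt\theta,\qquad R=k^{3/2},\qquad R_0=L^{1/\nu}.
\]
Choose $A$ so that $L^{1/\nu+\tau'+10b}\le k^{1/100}$. Up to an error $2e^{-L}/\eta$, we may restrict the resolvent in $g_L$ to $[-R_0,R_0]$ on both sides.

\emph{Step 1: transfer matrices.} Let $E=\theta+n\cdot\omega=k_n^2$, so that $k/2\le k_n\le2k$. Use the variables $(\psi,\psi'/k_n)$. The transfer matrix from $-R$ to $x$ is $O(x)U(x)$, where $O$ is the free rotation and
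\[
dU=k_n^{-1}\mathcal N(x)U\,dB,\qquad \mathcal N=O^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}O,\qquad U(-R)=1.
\]
Let $2\le p\le ck^{1/2}$. By the Burkholder--Davis--Gundy inequality, $\sup\|U-1\|$ has $L^p$ norm at most $C\sqrt p\,k^{-1/4}$. A second application bounds the $L^p$ norm of $k_n^{-1}\int\mathcal N(U-1)dB$ by $Cpk^{-1/2}$. Take $p=ck^{1/8}$. Outside an event of probability $e^{-L}$, for all $|n|\le L$,
\begin{equation}\label{Uexp}
\sup_{|x|\le R}\|U-1\|\le k^{-1/8},\qquad\Big\|U(R)-1-\frac1{k_n}\int_{-R}^R\mathcal N\,dB\Big\|\le k^{-3/8}.
\end{equation}
Assume \eqref{Uexp}. All transfer matrices in $[-R,R]$ are then bounded. Replacing $E$ by $z=E+i\eta$ changes them by $O(\eta R/k)=O(1/k)$.

Let $f$ be supported in $[-R_0,R_0]$ and put $\psi=(H-z)^{-1}f$. Under the two linear conditions $\psi(0)=\psi'(0)=0$, Duhamel's formula gives $\|\psi\|_{L^2[-R_0,R_0]}\le CR_0k^{-1}\|f\|$. Taking $n=0$ gives (1) at this net point.

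\emph{Step 2: the resonance condition.} Let $\psi_\pm$ be the solutions at $z$ that are square integrable at $\pm\infty$, normalized to have unit data $v_\pm\in\mathbb C^2$ at $\pm R$. The $v_\pm$ can be chosen to depend only on the noise outside $[-R,R]$, on which we condition. Write the Wronskian of $\psi_-$ and $\psi_+$ as $k_nd$. The Green's function is $O(1/(k|d|))$ on $[-R,R]^2$. So $\|g_L(E)\|>\frac12$ forces $|d|\le CR_0/k\le k^{-1/2}$.

Let $\psi^0_\pm=p_\pm e^{ik_nx}+q_\pm e^{-ik_nx}$ be the free solutions with data $v_\pm$ at $\pm R$, and let $k_nd_0$ be their Wronskian. Then $|p_\pm|^2+|q_\pm|^2=\frac12$ and $|d_0|=2|p_-q_+-q_-p_+|$. By \eqref{Uexp}, $d=d_0+O(k^{-1/8})$ and
\[
d=d_0-\frac1{k_n}\int_{-R}^R\psi_-^0\psi_+^0\,dB+O(k^{-3/8}).
\]
In particular, resonance requires $|d_0|\le\frac12$. If $p_-p_+=q_-q_+=0$, then $|d_0|=1$. So by compactness, $|d_0|\le\frac12$ implies $|p_-p_+|+|q_-q_+|\ge c$. Then the real or the imaginary part of $\psi^0_-\psi^0_+$ has the form
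\[
f_n(x)=A_n\cos(2k_nx+\vartheta_n)+\mathrm{const},\qquad A_n\ge c.
\]
Thus resonance confines $\Gamma_n=k_n^{-1}\int_{-R}^Rf_n\,dB$ to an interval of length $Ck^{-3/8}$ determined by the outside noise.

\emph{Step 3: independence.} Take $M=\lceil L^{3\sigma}\rceil$ distinct sites $n$, all with $|d_0|\le\frac12$. The frequencies $0,\pm2k_n$ are $cL^{-\tau'}/k$ apart, and $MkL^{\tau'}\ll R$. So the Gram matrix of the corresponding exponentials on $[-R,R]$ is at least $R$. Hence the Gaussian vector $(\Gamma_n)$ has covariance at least $cR/k^2=ck^{-1/2}$. The probability that \eqref{Uexp} holds and all $M$ sites are resonant is therefore at most $(Ck^{-1/8})^M$.

There are at most $(2L+1)^{bM}$ choices of sites. The total probability of failure over the net is at most $\exp(CL^{2\sigma})(e^{-M}+e^{-L})$, which is summable in $L$.
\end{proof}

\subsection{The good potentials}
Let $P_L$ be the projection onto the span of the $\phi_j$ with $j$ in
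\[
J_L=\{j:\ |x_j|\le L^{2/\nu}+\la\mu_j\ra^{40}\}.
\]

\begin{theorem}\label{good}
There is $\tau=\tau(b)$ such that almost surely Lemmas \ref{sule} and \ref{high} hold, the latter with $\tau'=2\tau+b+5$, together with the following.
\begin{enumerate}
\item For large $L$, $\|\rho(1-P_L)\|\le e^{-L}$ and $\mu_j\ge-L$ on $J_L$. There are at most $(L+X)^C$ indices $j\in J_L$ with $|\mu_j|\le X$, and they satisfy $h_j\le(L+X)^C$.
\item For any separated family put $\mu=(\mu_{\alpha_1},\dots,\mu_{\alpha_b})$. For large $X$, $h_j,h_{j'}\le X$ and $0<|n|\le X$,
\begin{align}
|\mu_j-\mu_{j'}|&\ge X^{-\tau}&&\text{if }j\ne j',\label{d0}\\
|n\cdot\mu|&\ge X^{-\tau},\label{d1}\\
|n\cdot\mu+\mu_j-\mu_{j'}|&\ge X^{-\tau}&&\text{if }|n|\ge2,\label{d2}\\
|n\cdot\mu-\mu_j|&\ge X^{-\tau}&&\text{if }\textstyle\sum n_k=1,\ (n,j)\notin\{(e_k,\alpha_k)\}_{k=1}^b.\label{d3}
\end{align}
\item Separated families exist with eigenvalues in any prescribed nonempty open intervals.
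\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be a large integer and $Y=X^{22}$. Let $\chi$ be a smooth cutoff supported in $(-Y,Y)$ and equal to $1$ on $[-Y/2,Y/2]$. By Lemma \ref{sule}, if $h_j\le X$ then
\begin{equation}\label{quasi}
\|\phi_j-\chi\phi_j\|+\|(H_Y-\mu_j)\chi\phi_j\|\le e^{-X}.
\end{equation}

(1) Integrating \eqref{count} over $[-Y,Y]$ gives $\#\{h_j\le X\}\le X^C$. The lower bound on $H_Y$ and \eqref{quasi} give $\mu_j\ge-C(\log h_j)^2$. These imply the assertions about $J_L$. For $j\notin J_L$, Lemma \ref{sule} gives $\|\rho\phi_j\|\le Ce^{-(|x_j|/2)^\nu}$, while $|x_j|^\nu\ge L^2$ and $h_j\le3|x_j|$. Summing over $j$ bounds $\rho(1-P_L)$.

(2) By \eqref{quasi} and Lemma \ref{minami}, each $(\mu_j,\phi_j)$ with $h_j\le X$ is within $e^{-X/2}$ of an eigenpair of $H_Y$. Distinct $j$ give distinct eigenpairs, by orthogonality. We may assume that the $I_k$ have rational endpoints, which leaves countably many choices. Lemmas \ref{minami} and \ref{harm} now give the four bounds. In \eqref{d3}, either $n$ has a negative entry, or $n=e_k$ and \eqref{d0} applies.

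(3) Every open interval contains infinitely many eigenvalues, and by the count above their centers are unbounded. Choose $y_k=|x_{\alpha_k}|$ large with $y_{k+1}\ge4y_k$, and let $I_k$ have center $x_{\alpha_k}$ and radius $y_k^{3/4}$. Lemma \ref{sule} gives the concentration. It also gives $\mathcal A_{kk}\ge cy_k^{-3/4}$, and $\mathcal A_{kl}\le C\exp(-y_l^{3/8})$ for $k<l$. So $\mathcal A$ is invertible.
\end{proof}

From now on we fix a realization as in Theorem \ref{good} and a separated family, and $\delta$ is small.

\section{Large deviation theorem}

Fix $C_0$ and put $L_*=(\log\frac1\delta)^{1/(2\nu)}$, so that $\delta\ge e^{-L^{2\nu}}$ for $L\ge L_*$. In this section $|\omega-\mu|\le C_0\delta$, and $\omega$ is $L$-Diophantine for all integers $L\ge L_*$. On $\ell^2(\Z^b;L^2(\R)^2)$ consider $T(\theta)=D(\theta)+W$, where $D$ is diagonal in $n$ with blocks
\[
D(\theta)(n)=\begin{pmatrix}H-\theta-n\cdot\omega&0\\0&H+\theta+n\cdot\omega\end{pmatrix},
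\]
and $(W\psi)(n)=\sum_m\rho\,w(n-m)\rho\,\psi(m)$. The $w(n)$ are $2\times2$ matrices of bounded real functions, with
\begin{equation}\label{wb}
w(-n)=w(n)^T,\qquad\sum_ne^{|n|^\kappa}\|w(n)\|\le C_0\delta.
\end{equation}
Let $T^L_Q(\theta)$ be the compression to the sites in $Q$ and the modes $J_L$. Translating $Q$ by $n$ amounts to replacing $\theta$ by $\theta+n\cdot\omega$. An \emph{$L$-rectangle} is a product $Q$ of integer intervals with $0\in Q\subset[-L,L]^b$.

For $\ell\le L$, we call $\theta$ \emph{$\ell$-regular for $J_L$} if for every $\ell$-rectangle $Q$,
\[
\|T_Q^L(\theta)^{-1}\|\le e^{\ell^{2\sigma}},\qquad\|T^L_Q(\theta)^{-1}(0,n)\|\le e^{-\ell^{5\sigma}}\quad(|n|\ge\ell/2).
\]
We call $\theta$ \emph{strongly $\ell$-regular} if this holds for $T^\ell_Q$ with $3\sigma/2$ and $6\sigma$ in place of $2\sigma$ and $5\sigma$.

We need three sets of resonances. The first is
\[
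\Sigma_{\ell,L}=\{\pm\mu_j-m\cdot\omega:\ j\in J_L,\ |m|\le\ell\}.
\]

The second is the set $Z_L$ of complex $\theta$ with $|\theta|\le2L^A$ at which $T^L_Q(\theta)$ is not invertible for some $L$-rectangle $Q$. We have $\#Z_L\le L^C$. This follows from Lemma \ref{cartan}, applied to $z\mapsto T_Q^L(z)$ with $d=4L^A$, $z_1=id/10$, $K=20/d$ and $M=L^C$.

For the third, let $T_\pm(\theta)$ be the diagonal blocks of $T^L_Q(\theta)$ with respect to its two components, and $W_{12},W_{21}$ the off-diagonal blocks. For $\theta\ge L^A/2$ we have $T_-(\theta)\ge\theta/2$. For real $\theta$ put
\[
S(\theta)=T_+(\theta)-W_{12}\,T_-\big(\max(\theta,L^A/2)\big)^{-1}W_{21}.
\]
This operator is self-adjoint, bounded below and has compact resolvent, and $S(\theta)+\theta$ is $\frac12$-Lipschitz. So its $i$-th eigenvalue decreases with slope at most $-\frac12$ and has a unique zero $z^+_{Q,i}$. Define $z^-_{Q,i}$ in the same way for negative $\theta$, exchanging the two components. Let $Y_L$ be the set of all $z^\pm_{Q,i}$, over all $L$-rectangles $Q$. By the min-max principle,
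\begin{equation}\label{lip}
|z^\pm_{Q,i}(\omega,W)-z^\pm_{Q,i}(\omega',W')|\le C\big(L|\omega-\omega'|+\|W-W'\|\big),
\end{equation}
and $|z^\pm_{Q,i}|\le X$ implies $i\le(L+X)^C$.

Small constants $c_0,c_1>0$, depending only on $b$, will be fixed below. For $L>\delta^{-c_0}$ put $\ell=\lfloor L^{c_1}\rfloor$ and consider the condition
\begin{equation}\tag{$\mathrm M_L$}
\begin{gathered}
|y-y'-n\cdot\omega|>2e^{-\ell^\sigma}\quad\text{for all }\ \ell^2\le|n|\le2L\\
\text{and all }\ y,y'\in(Y_\ell\cup\Sigma_{\ell,L})\cap[-3L^A,3L^A].
\end{gathered}
\end{equation}

\begin{theorem}\label{ldt}
Let $L\ge L_*$, and assume $(\mathrm M_{L'})$ for $\delta^{-c_0}<L'\le L$. Let $\theta$ be real.
\begin{enumerate}
\item[(a)] If $|\theta|\le e^{L^\sigma}$ and $\operatorname{dist}(\theta,Z_L\cup Y_L\cup\Sigma_{L,L})\ge e^{-L^\sigma}$, then $\theta$ is strongly $L$-regular. For $|\theta|\ge L^A$ the set $Z_L$ can be omitted.
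\item[(b)] There are $d$ and $K$, depending only on $L$ and $\delta$, with
\[
e^{-L^{2\nu}}\le d\le\min(1,\delta e^{L^\nu}),\qquad1\le dK\le e^{L^\nu},
\]
and the following property. If $|\theta|\le L^A$ and $Q$ is an $L$-rectangle, then $T_Q^L(\theta)$ has at most $L^\nu$ eigenvalues in $[-10d,10d]$, and $\|T^L_Q(\theta_1)^{-1}\|\le K$ for some real $\theta_1$ with $|\theta_1-\theta|\le d/10$.
\item[(c)] If $|\theta|\le L^A$ and $\|T_Q^L(\theta)^{-1}\|\le e^{L^{3\sigma/2}}$ for all $L$-rectangles $Q$, then $\theta$ is strongly $L$-regular.
\end{enumerate}
\end{theorem}

\subsection{Preparations}
All scales below are at least $L_*$, except the scale $0$.

\begin{lemma}\label{transfer}
Let $\ell\le L$. Suppose that $\theta$ is strongly $\ell$-regular for $W$, that $\operatorname{dist}(\theta,\Sigma_{\ell,L})\ge e^{-\ell^\sigma}$, and that $\|W'-W\|\le e^{-\ell}$. Then $\theta$ is $\ell$-regular for $J_L$ and $W'$.
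\end{lemma}

\begin{proof}
By Theorem \ref{good}(1), the new operator differs by $O(e^{-\ell})$ from the direct sum of $T^\ell_Q(\theta)$ and of $D(\theta)$ on the modes $J_L\setminus J_\ell$. Apply a Neumann series.
\end{proof}

Let $\Lambda$ be a rectangle and $f=T^L_\Lambda(\theta)\psi$. Let $y(n)$ denote either $\|\rho\psi(n)\|$ or $\|\psi(n)\|$, the first unless stated otherwise. We call $n\in\Lambda$ \emph{$(\ell,K)$-good} if
\[
y(n)\le K\max_{|m-n|\le\ell}\|f(m)\|+\frac1{10}\max_m e^{-\frac12(|n-m|-\ell)_+^\kappa}y(m).
\]
This property is preserved when $\ell$ or $K$ increases.

\begin{lemma}\label{crit}
\begin{enumerate}
\item If $\theta+n\cdot\omega$ is $\ell$-regular for $J_L$, then $n$ is $(\ell,e^{2\ell^{2\sigma}})$-good for both choices of $y$.
\item Let $G$ be the inverse of $D(\theta)(n)$ on the modes $J_L$. If $\|G\|\le K$ and $\|\rho G\rho\|\le\delta^{-1/2}$, then $n$ is $(0,K)$-good. If $K\le\delta^{-1/2}$, this holds for both choices of $y$.
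\end{enumerate}
\end{lemma}

\begin{proof}
For (2) use $\psi(n)=G(f-W\psi)(n)$ and \eqref{wb}. For (1) let $G$ be the inverse on $\Lambda'=\Lambda\cap(n+[-\ell,\ell]^b)$. Then
\[
\psi(n)=\sum_{m\in\Lambda'}G(n,m)\Big(f(m)-\sum_{m'\in\Lambda\setminus\Lambda'}\rho\,w(m-m')\rho\,\psi(m')\Big).
\]
Here $|m-m'|\ge|n-m'|-\ell$. Also, either $|n-m|\ge\ell/2$ or $|m-m'|\ge\ell/2$, so that $\|G(n,m)\|e^{-|m-m'|^\kappa/2}\le e^{-\ell^{5\sigma}}$. Now sum, using \eqref{wb}.
\end{proof}

\begin{lemma}\label{weight}
Let $\ell\le R^{1-\kappa}$, and let $\varphi:\Z^b\to[0,\frac12R^\kappa]$ be Lipschitz with constant $\frac12R^{\kappa-1}$. If all sites of $\Lambda\setminus\mathfrak B$ are $(\ell,K)$-good, then
\[
\max_\Lambda e^\varphi y\le\max\Big(4K\max_\Lambda e^\varphi\|f\|,\ \max_{\mathfrak B}e^\varphi y\Big).
\]
\end{lemma}

\begin{proof}
Since $R^{\kappa-1}\min(t,R)\le t^\kappa$, we have $|\varphi(n)-\varphi(m)|\le\frac12+\frac12(|n-m|-\ell)_+^\kappa$. If the maximum is attained at a good site, multiply the inequality at that site by $e^{\varphi(n)}$ and absorb the last term.
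\end{proof}

\begin{lemma}\label{annulus}
Suppose that $\|T_Q^L(\theta)^{-1}\|\le e^{L^{3\sigma/2}}$ for all $L$-rectangles $Q$. Suppose also that, outside a set of at most $L^{3\sigma}$ sites, all sites are $(L^{1/2},e^{L^{3\sigma/2}})$-good, for every such $Q$ and every $\psi$. Then $\theta$ is strongly $L$-regular.
\end{lemma}

\begin{proof}
Let $f$ be a unit vector at a site $n'$ with $|n'|\ge L/2$, and put $\psi=T_Q^L(\theta)^{-1}f$. With $R=L^{1-4\sigma}$, choose $t$ such that $[t-2R,t+2R]\subset(0,L/2)$ contains no value $|n|$ of an exceptional site. Apply Lemma \ref{weight} with $\varphi=\frac12R^\kappa$ for $||n|-t|\le R$ and $\varphi=0$ for $||n|-t|\ge2R$. It gives
\[
\|\rho\psi(n)\|\le4\exp\big(L^{3\sigma/2}-\tfrac12R^\kappa\big)\quad\text{for }\ ||n|-t|\le R.
\]
On $Q'=Q\cap[-t,t]^b$ we have $T^L_{Q'}\psi=-P_LW(1_{Q\setminus Q'}\psi)$. Each site of $Q\setminus Q'$ either lies in this annulus or is at distance at least $R$ from $Q'$. Hence $\|\psi(0)\|\le L^C\exp(2L^{3\sigma/2}-\frac12R^\kappa)\le e^{-L^{6\sigma}}$.
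\end{proof}

\subsection{Large deviation theorem at high energies}
We prove (a) for $\theta\ge L^A$; the case $\theta\le-L^A$ is symmetric. Since $S(\theta)$ is the Schur complement of $T_-(\theta)$, the distance from $Y_L$ gives $\|T^L_Q(\theta)^{-1}\|\le Ce^{L^\sigma}$.

Let $E=\theta+n\cdot\omega$. The distance from $\Sigma_{L,L}$ gives $\|(H-E)^{-1}P_L\|\le e^{L^\sigma}$. Therefore
\begin{equation}\label{realE}
\|\rho(H-E)^{-1}P_L\rho-g_L(E)\|\le\eta e^{2L^\sigma}+e^{-2L}/\eta\le1.
\end{equation}
Also $\|(H+E)^{-1}P_L\|\le1$. By Lemmas \ref{high}(2) and \ref{crit}(2), all but $L^{3\sigma}$ sites are $(0,e^{L^\sigma})$-good. Lemma \ref{annulus} concludes.

For $|\theta|\le L^A$, (a) follows from (b) and (c). Indeed, Lemma \ref{cartan} applied to $z\mapsto T^L_Q(\theta+z)$ gives
\begin{equation}\label{afterC}
\|T_Q^L(\theta)^{-1}\|\le d^{-1}\big(Ce^{L^\sigma}\big)^{CL^{2\nu}}\le e^{L^{3\sigma/2}}.
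\end{equation}
It remains to prove (b) and (c). Write $\theta_n=\theta+n\cdot\omega$, so that $|\theta_n|\le2L^A$ for $|n|\le L$.

\subsection{Large deviation theorem for small scales: $L\le\delta^{-c_0}$}
Consider the triples $(n,j,\pm)$ with $|n|\le L$, $j\in J_L$ and $|\mu_j\mp\theta_n|\le\delta^{1/2}$. For these, $h_j\le L^C$. Let $c_0$ be small. By \eqref{d2}, two triples with the same sign have $|n-n'|\le1$. By \eqref{d0}, $n$ and the sign determine $j$. So there are at most $2^{b+1}$ triples.

All sites that occur in no triple are $(0,\delta^{-1/2})$-good, and Lemma \ref{annulus} gives (c).

For (b) take $d=L\delta$ and $K=1/\delta$. Since $\|W\|\le C_0\delta$, the operator $T_Q^L(\theta)$ has at most $2^{b+1}$ eigenvalues in $[-\frac12\delta^{1/2},\frac12\delta^{1/2}]\supset[-10d,10d]$. Within $d/10$ of $\theta$ there is $\theta_1$ at which all entries of $D$ have modulus at least $(C_0+1)\delta$, because only the above triples need to be avoided. There $\|T^L_Q(\theta_1)^{-1}\|\le K$.

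\subsection{Large deviation theorem for large scales: $L>\delta^{-c_0}$}
Assume the theorem at smaller scales, and let $\ell=\lfloor L^{c_1}\rfloor$. Then $\ell\ge L_*$ and $3L^A\le e^{\ell^\sigma}$. The exponents $C$ in the bounds $\ell^C$ below do not depend on $c_1$. We fix $c_1\le\nu\sigma/3$ so small that these bounds are at most $L^\nu$.

\emph{Step 1: few resonant sites.} Call $n\in[-L,L]^b$ resonant if $\theta_n$ is within $e^{-\ell^\sigma}$ of $Z_\ell\cup Y_\ell\cup\Sigma_{\ell,L}$. By (a) at scale $\ell$ and Lemmas \ref{transfer} and \ref{crit}(1), the other sites are $(\ell,e^{2\ell^{2\sigma}})$-good.

Since $\omega$ is $L$-Diophantine, each point of $Z_\ell$ accounts for at most one resonant site. By $(\mathrm M_L)$, the sites accounted for by $Y_\ell\cup\Sigma_{\ell,L}$ are within $\ell^2$ of one another. So there are at most $\ell^C$ resonant sites, and Lemma \ref{annulus} gives (c).

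\emph{Step 2: few small eigenvalues.} Let $n$ be resonant and $E=\pm\theta_n$. Let $\Pi_E$ project onto the modes $j\in J_L$ with $|\mu_j-E|<e^{-\ell^\sigma}$. By \eqref{d0} its rank is at most one. Put $G_E=(H-E)^{-1}(P_L-\Pi_E)$, so that $\|G_E\|\le e^{\ell^\sigma}$. We claim that
\[
\|\rho G_E\rho-K_E\|\le3\quad\text{for some $K_E$ of rank at most }\ell^C.
\]
If $E\le\ell^A$, let $K_E$ be the contribution of the modes $j\in J_\ell$ with $|\mu_j-E|\le1$. The rest of $J_\ell$ contributes at most $1$, and the modes outside $J_\ell$ at most $e^{-2\ell+\ell^\sigma}$. If $E>\ell^A$, then as in \eqref{realE}, $\rho G_E\rho$ is within $1$ of $g_\ell(E)$, up to rank one. Lemma \ref{high}(1) at scale $\ell$ then proves the claim.

At each resonant site, and for both components, impose the linear conditions
\[
\Pi_E\psi^\pm(n)=0,\qquad K_E\Big(\sum_mw(n-m)\rho\psi(m)\Big)^\pm=0.
\]
They define a subspace of codimension at most $\ell^C$. For $\psi$ in this subspace and $f=T_Q^L(\theta)\psi$, we have $\psi^\pm(n)=G_E(f-W\psi)^\pm(n)$. So the resonant sites are $(0,e^{\ell^\sigma})$-good. Lemma \ref{weight} with $\varphi=0$ gives $\max\|\rho\psi(n)\|\le4e^{2\ell^{2\sigma}}\|f\|$. At every site, resonant or not, $\|\psi(n)\|\le e^{\ell^\sigma}\|(f-W\psi)(n)\|$. Therefore $\|\psi\|\le e^{\ell/2}\|f\|$ on the subspace. With $d=e^{-\ell}$, there are thus at most $\ell^C$ eigenvalues in $[-10d,10d]$.

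\emph{Step 3: a point of invertibility.} Let $\ell_1=\lfloor L^\nu\rfloor$. Consider the $\theta_1$ within $d/10$ of $\theta$ for which some $\theta_1+n\cdot\omega$, $|n|\le L$, is within $e^{-\ell_1^\sigma}$ of $Z_{\ell_1}\cup Y_{\ell_1}\cup\Sigma_{\ell_1,L}$. They form a set of measure at most $L^Ce^{-\ell_1^\sigma}<d/10$. For any other $\theta_1$ in this range, all sites are $(\ell_1,e^{2\ell_1^{2\sigma}})$-good with $y=\|\psi\|$. Lemma \ref{weight} with $\varphi=0$ gives $\|T^L_Q(\theta_1)^{-1}\|\le K:=e^{L^\nu}$. This proves (b), and Theorem \ref{ldt}. \qed

\section{The nonlinear analysis}

\subsection{The equation and its linearization}
We seek real coefficients $\hat u(n)\in\mathcal D(H)$, indexed by $n\in\mathcal Z=\{n\in\Z^b:\sum n_k=1\}$, and write $u$ for $\hat u$. Equation \eqref{nls} becomes
\[
F(u)(n):=(H-n\cdot\omega)u(n)+\delta\sum_{n_1-n_2+n_3=n}u(n_1)u(n_2)u(n_3)=0.
\]
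We use this formula also for complex $u$ and $\omega$, without conjugation. Put
\[
p(m)=\sum_{n_1-n_2=m}u(n_1)u(n_2),\qquad q(m)=\sum_{n_1+n_2=m}u(n_1)u(n_2).
\]
Then $F'(u)h=(H-n\cdot\omega)h+\mathcal Wh$, where
\[
(\mathcal Wh)(n)=\delta\sum_m\big(2p(n-m)+q(n+m)\big)h(m).
\]
Extend $h$ by zero to $\Z^b$ and set $\tilde h(n)=h(-n)$. Then
\begin{equation}\label{double}
T(0)(h,\tilde h)=\big(F'(u)h,\widetilde{F'(u)h}\big)\quad\text{for}\quad w(m)=\frac\delta{\rho^2}\begin{pmatrix}2p(m)&q(m)\\q(-m)&2p(m)\end{pmatrix}.
\end{equation}
For real $u$, \eqref{wb} holds as long as $[u]:=\sum_ne^{|n|^\kappa}\|u(n)/\rho\|_\infty$ stays bounded.

\subsection{The $Q$-equations}
Let $\Pi_S$ project onto the span of the $b$ vectors $\phi_{\alpha_k}1_{n=e_k}$. At $u=\sum a_k\phi_{\alpha_k}1_{n=e_k}$, the components of $\Pi_SF(u)$ are
\begin{equation}\label{Qeq}
a_k\Big(\mu_{\alpha_k}-\omega_k+\delta\sum_l\mathcal A_{kl}a_l^2\Big).
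\end{equation}
They vanish when \eqref{freq} holds. Let $\Omega$ be the image of $[1,2]^b$ under \eqref{freq}. It is a parallelepiped of size $\delta$, and $a=a(\omega)$ is holomorphic on a complex $c\delta$-neighborhood of it. The \emph{proportion} of a subset of $\Omega$ is its measure divided by $|\Omega|$.

We solve the $Q$-equations together with the others, in the norm
\[
\|f\|_*=\|f\|+\delta^{-1}\|\Pi_Sf\|,
\]
where $\|\cdot\|$ is the norm of $\ell^2(\mathcal Z;L^2)$.

\subsection{The induction hypothesis}
Put $N_0=\lceil(\frac14\log\frac1\delta)^{10}\rceil$ and
\[
N_r=8^rN_0,\quad X_r=N_r^{22},\quad\varepsilon_r=e^{-2N_r^\kappa},\quad K_r=e^{(\log N_r)^{12}},\quad\varrho_r=\delta K_r^{-3}.
\]
Thus $\varepsilon_0\sim\delta^{1/2}$, and $K_{r+1}=\varepsilon_r^{-o(1)}$ as $\delta\to0$, uniformly in $r$.

Let $\chi_r(x)=\chi(x/X_r)$, where $\chi$ is smooth, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\Pi_r$ project onto the sites $|n|\le N_r$ and the modes $J_{N_r}$. For $L\ge L_*$, let $r(L)$ be the least $r$ with $\varepsilon_r^{1/4}\le e^{-L}$. Then $N_{r(L)}\le CL^{10}$.

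At step $r$ we have Borel sets $\Omega\supset\Omega_0\supset\dots\supset\Omega_r$ and a function $u_r(\omega)$. It is holomorphic on the complex $\varrho_r$-neighborhood of $\Omega_r$, and real for real $\omega$. We write $W_r,\mathcal W_r$ for the associated operators. We assume:

\begin{itemize}
\item[\bf Hi.] $u_r$ is supported in $|n|\le N_r$, $|x|\le2X_r$, and $\|F(u_r)\|_*\le\varepsilon_r$.
\item[\bf Hii.] If $r\ge1$, then $\sum_n\|(u_r-u_{r-1})(n)\|_\infty\le\varepsilon_{r-1}^{9/10}$ and $[u_r-u_{r-1}]\le\varepsilon_{r-1}^{1/4}$.
\item[\bf Hiii.] If $r\ge1$ and $\omega\in\Omega_r$, then $\|h\|\le K_r\|\Pi_rF'(u_{r-1})h\|_*$ for $h\in\operatorname{Ran}\Pi_r$.
\item[\bf Hiv.] Every $\omega\in\Omega_r$ is $L$-Diophantine for all $L\ge L_*$. If $L>\delta^{-c_0}$ and $r(L)<r$, then $(\mathrm M_L)$ holds for all $W$ with $\|W-W_{r(L)}(\omega)\|\le e^{-L}$.
\end{itemize}

We start with $u_0=\sum a_k(\omega)\chi_0\phi_{\alpha_k}1_{n=e_k}$. By \eqref{Qeq} and Lemma \ref{sule}, $\|F(u_0)\|_*\le C\delta$ and $[u_0]\le C$. Let $\Omega_0$ consist of the $\omega\in\Omega$ that are $L$-Diophantine for all $L\ge L_*$. By \eqref{d1}, the conditions with $L\le\delta^{-1/(\tau+2)}$ hold on all of $\Omega$. The others remove a proportion at most $C\delta^{-1}\sum_{L>\delta^{-1/(\tau+2)}}L^{b-\tau'}\le C\delta$.

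Hii has three consequences. First, \eqref{wb} holds with a fixed $C_0$. Second, $\|W_s-W_{r(L)}\|\le e^{-L}$ for $s\ge r(L)$. Third, if $\omega\in\Omega_r$, and either $\omega'\in\Omega_r$ or $|\omega'-\omega|\le\varrho_r/2$, then
\begin{equation}\label{Wlip}
\sum_ne^{|n|^\kappa}\|w_r(n;\omega)-w_r(n;\omega')\|\le C|\omega-\omega'|.
\end{equation}
Indeed, $u_0$ has Lipschitz constant $C/\delta$ in the norm $[\,\cdot\,]$. The increment $u_s-u_{s-1}$ has Lipschitz constant $C\varepsilon_{s-1}^{1/4}/\varrho_s$: use Cauchy's estimate if $|\omega-\omega'|\le\varrho_s/2$, and Hii otherwise. These constants sum to $O(1/\delta)$, and $w$ carries a factor $\delta$.

\section{Proof of the Theorem}

Assume Hi--iv up to step $r$. Write $N=N_r$, $\Pi=\Pi_{r+1}$ and $P=P_{8N}$.

\subsection{Separation of the resonances}
Consider each $L>\delta^{-c_0}$ with $r(L)=r$, and let $\ell=\lfloor L^{c_1}\rfloor$. The points of $Y_\ell\cup\Sigma_{\ell,L}$ in $[-4L^A,4L^A]$, taken with $W=W_r(\omega)$, are values of $L^C$ fixed functions of $\omega$. By \eqref{lip} and \eqref{Wlip}, these are $C\ell$-Lipschitz on $\Omega_r$.

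If $|n|\ge\ell^2$, then $y-y'-n\cdot\omega$ is monotone, with slope at least $1$ in modulus, in the coordinate where $|n_i|=|n|$. Removing a proportion $\delta^{-1}L^Ce^{-\ell^\sigma}$, we obtain $|y-y'-n\cdot\omega|>3e^{-\ell^\sigma}$ for all these functions and all $\ell^2\le|n|\le2L$. By \eqref{lip}, this gives Hiv at step $r+1$. Summed over all $L>\delta^{-c_0}$, the removed proportion is at most $\delta$. Call the remaining set $\Omega_r'$.

\subsection{Small scales: $8N\le\delta^{-c_0}$}
Put $\Omega_{r+1}=\Omega_r'$. By \eqref{d3}, with $c_0$ small, the entries $\mu_j-n\cdot\omega$ on $\operatorname{Ran}(\Pi-\Pi_S)$ have modulus at least $N^{-C}\ge\delta^{1/4}$. Differentiating \eqref{Qeq} and using Hii, we get
\[
\Pi_SF'(u_r)\Pi_S=\delta\big(2a_k\mathcal A_{kl}a_l+o(1)\big)_{k,l},
\]
whose inverse is $O(1/\delta)$. The off-diagonal blocks are $O(\delta)$. So the Schur complement on $\operatorname{Ran}\Pi_S$ differs from this block by $O(\delta^{7/4})$, and
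\[
\|h\|\le N^C\|\Pi F'(u_r)h\|_*\quad\text{on }\operatorname{Ran}\Pi.
\]
This is Hiii at step $r+1$. By the proof of Lemma \ref{crit}(2), the sites $3N<|n|\le8N$ are $(0,N^C)$-good for $\psi=(h,\tilde h)$ and $y=\|\psi\|$.

\subsection{Large scales: $8N>\delta^{-c_0}$}
Now $r\ge1$ and $\delta^{-1}\le N^C$. Put $L=\lfloor(\frac14\log N)^{1/\nu}\rfloor$ and $r'=r(L)$. Then $L\ge L_*$, $r'\le r$, $e^{L^\nu}\le N^{1/4}$, and $L^\sigma\sim(\frac14\log N)^5$. Theorem \ref{ldt} applies at scale $L$ to $(\omega,W_{r'}(\omega))$ for all $\omega\in\Omega_r'$.

Let $\Omega_{r+1}$ consist of the $\omega\in\Omega'_r$ such that
\begin{gather}
|n\cdot\omega\pm\mu_j|\ge e^{-L^\sigma}\quad\text{for }0<|n|\le9N,\ j\in J_{8N},\label{ex1}\\
n\cdot\omega\text{ is strongly $L$-regular for }W_{r'}(\omega)\quad\text{for }N/2\le|n|\le8N.\label{ex2}
\end{gather}

\begin{lemma}\label{measure}
The proportion of $\Omega_r'\setminus\Omega_{r+1}$ is at most $1/N$.
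\end{lemma}

\begin{proof}
Condition \eqref{ex1} removes a proportion $N^Ce^{-L^\sigma}$. Fix $n$ as in \eqref{ex2}, and choose $i$ with $|n_i|=|n|$.

Where $|n\cdot\omega|\ge L^A$, Theorem \ref{ldt}(a) and \eqref{ex1} show that it suffices to keep $n\cdot\omega$ at distance $e^{-L^\sigma}$ from $Y_L$. Only $N^C$ points of $Y_L$ matter, and they are $CL$-Lipschitz in $\omega$. Since $|n|\gg L$, this removes a proportion $N^Ce^{-L^\sigma}$.

Now let $\omega^0\in\Omega_r'$ with $\theta=n\cdot\omega^0\in[-L^A,L^A]$, and take $d,K$ from Theorem \ref{ldt}(b). Put $\omega(z)=\omega^0+ze_i/n_i$, so that $n\cdot\omega(z)=\theta+z$. For $|z|\le d$,
\[
|\omega(z)-\omega^0|\le2\delta N^{-3/4}\le\varrho_{r'}/2,
\]
because $N_{r'}\le(\log N)^C$. For an $L$-rectangle $Q$, let $\mathcal T(z)$ be $T^L_Q(\theta+z)$ formed with $\omega(z)$ and $W_{r'}(\omega(z))$. It is holomorphic in $z$. By \eqref{Wlip}, it differs by at most $CLd/N$ from $T_Q^L(\theta+z)$ formed with $\omega^0$ and $W_{r'}(\omega^0)$. Since $CLdK/N\le\frac12$, we have $\|\mathcal T(\theta_1-\theta)^{-1}\|\le2K$.

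Lemma \ref{cartan} now gives $\|\mathcal T(z)^{-1}\|\le e^{L^{3\sigma/2}}$, as in \eqref{afterC}, for real $|z|\le d/4$ outside a set of measure $dLe^{-L^\sigma}$. On each line parallel to $e_i$, cover the points $\omega^0$ by such segments, with overlap at most two. Their total length is $O(\delta)$. Summing over $Q$, we remove a proportion $L^Ce^{-L^\sigma}$. For the remaining $\omega$, Theorem \ref{ldt}(c) gives \eqref{ex2}.

Finally sum over $n$, and use $N^Ce^{-L^\sigma}\le1/N$.
\end{proof}

Let $\omega\in\Omega_{r+1}$, $h\in\operatorname{Ran}\Pi$ and $f=\Pi F'(u_r)h$. By \eqref{double}, \eqref{ex1}, \eqref{ex2} and Lemmas \ref{transfer} and \ref{crit}, the sites $N/2\le|n|\le8N$ are $(L,e^{2L^{2\sigma}})$-good for $\psi=(h,\tilde h)$ and $y=\|\psi\|$. Apply Lemma \ref{weight} with $R=N/2$ and $\varphi$ increasing from $0$ at $|n|=N/2$ to $\frac12R^\kappa$ at $|n|=N$. This gives
\begin{equation}\label{outer}
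\|1_{|n|>N}h\|\le N^C\big(e^{2L^{2\sigma}}\|f\|+e^{-cN^\kappa}\|h\|\big).
\end{equation}

Next compress $F'(u_r)$ to $|n|\le N$ and the modes $J_{8N}$. Up to an error $O(\varepsilon_{r-1}^{1/4}+e^{-N})$, this is the direct sum of $\Pi_rF'(u_{r-1})\Pi_r$ and a diagonal operator on the modes $J_{8N}\setminus J_N$. By Hiii and \eqref{ex1}, its inverse is bounded by $N^CK_re^{L^\sigma}$. Therefore
\[
\|1_{|n|\le N}h\|\le N^CK_re^{L^\sigma}\big(\|f\|+\|1_{|n|>N}h\|\big).
\]
Inserting \eqref{outer} and absorbing the term in $\|h\|$, we get
\[
\|h\|\le N^CK_re^{3L^{2\sigma}}\|f\|\le K_{r+1}\|f\|.
\]
Here we used $L^{2\sigma}\le(\log N)^{10}$ and $\log(K_{r+1}/K_r)\ge(\log N)^{11}$. This is Hiii at step $r+1$.

\subsection{The Newton step}
We now treat both ranges of scales together. For $\omega\in\Omega_{r+1}$, the operator $\Pi F'(u_r)\Pi$ is self-adjoint, and hence invertible by Hiii. Put
\[
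R=5N,\qquad\varphi(n)=\tfrac12R^{\kappa-1}\min\big((|n|-3N)_+,R\big).
\]
Since the sites $|n|>3N$ are good, Lemma \ref{weight} and Hiii give
\begin{equation}\label{winv}
\|e^\varphi h\|\le K_{r+1}^2\|e^\varphi\Pi F'(u_r)h\|_*,\qquad h\in\operatorname{Ran}\Pi.
\end{equation}
As $|\varphi(n)-\varphi(m)|\le\frac12|n\pm m|^\kappa$, we have $\|e^\varphi\mathcal W_re^{-\varphi}\|\le C\delta$. Likewise, by \eqref{Wlip}, a complex change of $\omega$ by $\varrho_{r+1}$ changes $e^\varphi\Pi F'(u_r)\Pi e^{-\varphi}$ by at most $CN\varrho_{r+1}$. So invertibility and \eqref{winv}, with an extra factor $2$, extend to the $\varrho_{r+1}$-neighborhood of $\Omega_{r+1}$. There we define
\[
h=-(\Pi F'(u_r)\Pi)^{-1}\Pi F(u_r),\qquad u_{r+1}=u_r+\chi_{r+1}h.
\]
Since $F(u_r)$ is supported in $|n|\le3N$, we have $\|e^\varphi h\|\le2K_{r+1}^2\varepsilon_r$.

Put $g=F(u_r)+1_{|n|\le8N}\mathcal W_rh$. It is supported in $|x|\le2X_r$, and
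\begin{equation}\label{heq}
(H-n\cdot\omega)h(n)=-Pg(n).
\end{equation}
By \eqref{ell},
\[
\sum_n\|\chi_{r+1}h(n)\|_\infty\le N^CK_{r+1}^2\varepsilon_r\le\varepsilon_r^{9/10}.
\]
On the support of $\chi_{r+1}h$, the weight $e^{|n|^\kappa}/\rho$ is at most $\exp((8^\kappa+o(1))N^\kappa)$, and $8^\kappa<1.24$. This proves Hii.

By \eqref{heq}, the new error is
\begin{equation}\label{err}
F(u_{r+1})=1_{|n|>8N}\mathcal W_rh+\chi_{r+1}(1-P)g+[H,\chi_{r+1}]h+\mathcal R,
\end{equation}
where $\mathcal R$ collects the terms of degree two and three in $h$. We have $\|\mathcal R\|\le\delta N^CK_{r+1}^4\varepsilon_r^2$. The first term has no component on $\operatorname{Ran}\Pi_S$, and is at most $e^{-R^\kappa/2}K_{r+1}^2\varepsilon_r$. For the second, Theorem \ref{good}(1) gives
\[
\|(1-P)g\|\le e^{-8N}\|g/\rho\|\le e^{-7N}.
\]
The third is handled by the following lemma.

\begin{lemma}\label{cut}
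$\|[H,\chi_{r+1}]h\|\le e^{-N}$.
\end{lemma}

\begin{proof}
Fix $n$ and put $E=n\cdot\omega$. By \eqref{ell} and \eqref{heq}, it suffices to show that $h(n)$ has $L^2$ norm at most $e^{-2N}$ on $\{|x|\ge X_{r+1}-1\}$. We drop $n$ from the notation.

Let $G=(H-E-i)^{-1}$ and $M=8N$. Since $|\operatorname{Im}E|\ll1/N$, we have $\|G^m\|\le2$ for $m\le M$. Iterating $h=G(H-E)h-iGh$ gives
\[
h=-\sum_{m<M}(-i)^mG^{m+1}Pg+(-iG)^Mh.
\]
In the sum we may replace $Pg$ by $g$, at a cost $2Me^{-7N}$.

We now use the argument of Combes and Thomas \cite{CT}. Take a smooth $\zeta$, equal to $0$ for $|x|\le2X_r$ and to $N^2$ for $|x|\ge X_{r+1}/2$, with $|\zeta'|,|\zeta''|\le N^{-10}$. By \eqref{ell}, $\|(e^\zeta He^{-\zeta}-H)G\|\le\frac14$, so $\|e^\zeta Ge^{-\zeta}\|\le2$. Hence the sum is $O(2^Me^{-N^2})$ on $\{|x|\ge X_{r+1}/2\}$.

In $(-iG)^Mh$, the modes with $|\mu_j-E|\ge2$ contribute at most $2^{-M}\|h\|$. At most $N^C$ other modes occur, and we apply Lemma \ref{sule} to each. If $|x_j|\le X_{r+1}/2$, then $\phi_j$ has norm at most $e^{-N^2}$ on $\{|x|\ge X_{r+1}-1\}$. Otherwise $|\la\phi_j,g\ra|\le e^{-N^2}$, and $|\mu_j-E|\ge1/K_{r+1}$ by \eqref{d3} or \eqref{ex1}. Then \eqref{heq} gives $|\la\phi_j,h\ra|\le K_{r+1}e^{-N^2}$.
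\end{proof}

We have $\delta^{-1}\le e^{4N^\kappa}$ and $\frac125^\kappa>0.58$. So \eqref{err} yields
\[
\|F(u_{r+1})\|_*\le e^{-(2.58-o(1))N^\kappa}\le e^{-2\cdot8^\kappa N^\kappa}=\varepsilon_{r+1}.
\]
This is Hi, and the induction is complete.

\begin{proof}[\bf Proof of Theorem \ref{main}]
The complement of $\bigcap_r\Omega_r$ in $\Omega$ has proportion at most
\[
C\delta+\sum_{8N_r>\delta^{-c_0}}N_r^{-1}\le C\delta^{c_0}.
\]
Let $A_\delta$ be the preimage of $\bigcap_r\Omega_r$ under \eqref{freq}. It has measure at least $1-\delta^{c_0/2}$. For $a\in A_\delta$, $\omega$ is rationally independent by Hiv.

By Hii, $u_r$ converges in the norm $[\,\cdot\,]$ to some $\hat u$, which therefore has the stated decay. Moreover $\sum_n\|(\hat u-u_0)(n)\|_\infty\le2\varepsilon_0^{9/10}$, which gives the stated approximation. By Hi and the closedness of $H$, we have $\hat u(n)\in\mathcal D(H)$ and $F(\hat u)=0$. This equation also shows that $\sum_n\|H\hat u(n)\|<\infty$. So $\sum_n\hat u(n)e^{-in\cdot\omega t}$ solves \eqref{nls} in the stated class. The last assertion of the theorem is Theorem \ref{good}(3).
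\end{proof}

\appendix
\section{Proof of Lemma \ref{local}}\label{appA}

Subtracting a constant, assume $|B|\le\beta=\beta_m$ on $\Delta_m$. Integration by parts gives
\[
\Big|\int|\psi|^2dB\Big|\le C\beta\big(\|\psi\|\,\|\psi'\|+\|\psi\|^2\big),
\]
and hence \eqref{form}.

For $|x-y|\le t\le1$, the identity $\psi'(x)-\psi'(y)=\int_y^x\psi\,dB-\int_y^xH\psi$ gives
\[
|\psi'(x)-\psi'(y)|\le2\beta\|\psi\|_\infty+\beta t\|\psi'\|_\infty+\|H\psi\|.
\]
Take $t=1/(2+2\beta)$ and average over $y$ in an interval of length $t$ containing $x$. This yields $\|\psi'\|_\infty\le C(1+\beta)\|\psi\|_\infty+C\|H\psi\|$. Combine it with $\|\psi\|_\infty\le s\|\psi'\|_\infty+s^{-1/2}\|\psi\|$ for $s=c/(1+\beta)$ to get \eqref{ell}.

Finally, for any $k\ne0$ the vector $(\psi,(\psi'-B\psi)/k)$ solves a first order system with matrix
\[
\begin{pmatrix}B&k\\-(z+B^2)/k&-B\end{pmatrix}.
\]
Take $k=\sqrt z$ if $|z|\ge(1+\beta)^2$, and $k=1+\beta$ otherwise. The Hermitian part of the matrix is then $O(1+\beta+|\operatorname{Im}\sqrt z|)$, and Gronwall's inequality gives \eqref{tm}. \qed

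\section{A Cartan estimate}

The following is a variant of \cite[Prop.~14.1]{B1}.

\begin{lemma}\label{cartan}
Let $T_0$ be self-adjoint, and suppose that its spectral projection $\Pi$ on $[-10d,10d]$ has rank at most $M$, where $M\ge1$. Let $T(z)-T_0$ be holomorphic, with norm at most $2d$, for $|z|\le d$. Suppose that $\|T(z_1)^{-1}\|\le K$ for some $|z_1|\le d/10$, where $dK\ge1$. Put $\Lambda=M\log(20dK)$.

Then $T(z)$ is invertible for $|z|\le d/2$, except at no more than $C\Lambda$ points. If $|z|\le d/4$ and $z$ is at distance at least $\epsilon d$ from these points, where $0<\epsilon\le1$, then
\[
\|T(z)^{-1}\|\le d^{-1}(C/\epsilon)^{C\Lambda}.
\]
\end{lemma}

\begin{proof}
The block of $T(z)$ on $\operatorname{Ran}(1-\Pi)$ has an inverse of norm at most $1/(8d)$. Its Schur complement $S(z)$ on $\operatorname{Ran}\Pi$ satisfies $\|S\|\le13d$ and $S^{-1}=\Pi T^{-1}\Pi$. So $f=\det(S/13d)$ is holomorphic, with $|f|\le1$ and $|f(z_1)|\ge e^{-\Lambda}$.

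By Jensen's formula, $f$ has at most $C\Lambda$ zeros in $|z-z_1|\le0.6d$. Divide by their Blaschke product for the disc $|z-z_1|<0.9d$, and apply Harnack's inequality in the smaller disc. This gives $|f(z)|\ge(\epsilon/C)^{C\Lambda}$ at the points in question. Finally $\|S^{-1}\|\le1/(13d|f|)$ and $\|T^{-1}\|\le C(d^{-1}+\|S^{-1}\|)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} C. Albanese and J. Fr\"ohlich, Periodic solutions of some infinite-dimensional Hamiltonian systems associated with non-linear partial difference equations I, \emph{Comm. Math. Phys.} 116 (1988).
\bibitem{BB} M. Berti and P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential, \emph{J. Eur. Math. Soc.} 15 (2013).
\bibitem{B1} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Ann. of Math. Studies 158, Princeton, 2005.
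\bibitem{B2} J. Bourgain, Nonlinear Schr\"odinger equation with a random potential, \emph{Illinois J. Math.} 50 (2006).
\bibitem{BGS} J. Bourgain, M. Goldstein and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential, \emph{Acta Math.} 188 (2002).
\bibitem{BW} J. Bourgain and W.-M. Wang, Quasi-periodic solutions of nonlinear random Schr\"odinger equations, \emph{J. Eur. Math. Soc.} 10 (2008).
\bibitem{CH} J.-M. Combes and P. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions, \emph{J. Funct. Anal.} 124 (1994).
\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993).
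\bibitem{DJLS} R. del Rio, S. Jitomirskaya, Y. Last and B. Simon, Operators with singular continuous spectrum IV, \emph{J. Anal. Math.} 69 (1996).
\bibitem{DJY1} Y. Dong, W. Jian and X. Yuan, Almost-sure quenched KAM tori for cubic NLS with a spatial white-noise potential, arXiv:2609.22808.
\bibitem{DJY2} Y. Dong, W. Jian and X. Yuan, Almost-sure quenched KAM tori for nonlinear wave equations with a spatial white-noise potential, arXiv:2611.26634.
\bibitem{DL} L. Dumaz and C. Labb\'e, Anderson localization for the 1-d Schr\"odinger operator with white noise potential, \emph{J. Funct. Anal.} 286 (2024); arXiv:2212.04862.
\bibitem{FKS} S. Fishman, Y. Krivolapov and A. Soffer, The nonlinear Schr\"odinger equation with a random potential: results and puzzles, \emph{Nonlinearity} 25 (2012).
\bibitem{FSW} J. Fr\"ohlich, T. Spencer and C. E. Wayne, Localization in disordered, nonlinear dynamical systems, \emph{J. Stat. Phys.} 42 (1986).
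\bibitem{GT} B. Gr\'ebert and L. Thomann, KAM for the quantum harmonic oscillator, \emph{Comm. Math. Phys.} 307 (2011).
\bibitem{K} F. Klopp, Inverse tunneling estimates and applications to the study of spectral statistics of random operators on the real line, \emph{J. Reine Angew. Math.} 690 (2014).
\bibitem{KS} S. Kotani and B. Simon, Localization in general one-dimensional random systems II, \emph{Comm. Math. Phys.} 112 (1987).
\bibitem{LW} W. Liu and W.-M. Wang, Nonlinear Anderson localized states at arbitrary disorder, arXiv preprint (2022); \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{MZ} A. Mouzard and I. Zachhuber, Nonlinear Schr\"odinger equations with spatial white noise potential on full space for $d\le3$, arXiv:2604.15226.
\bibitem{SW} Y. Shi and W.-M. Wang, Anderson localized states for the quasi-periodic nonlinear Schr\"odinger equation on $\Z^d$, arXiv:2405.17513.
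\bibitem{SoW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} 136 (1999).
\end{thebibliography}

\end{document}
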